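\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\hb}{{\bar h}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Analyticity and Operator Product Expansions\\ in 2D Critical Percolation}
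\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The correlation functions of a conformal field theory are expected to be real analytic and to obey an operator product expansion (OPE). We prove both properties for the scaling limit of critical site percolation on the triangular lattice. All $n$-point connection probabilities are real analytic. When any number of points merge, they have an asymptotic expansion to all orders in powers and logarithms. Up to nonnegative integers, the exponents belong to the spectrum predicted by Di Francesco, Saleur and Zuber for the Potts model at $Q=1$.

We also construct a space of local fields which contains the percolation spin field and is closed under the OPE. It is graded by conformal weights in the same spectrum, and its weight spaces are finite dimensional for each set of cluster labels. The terms of the OPE do not depend on the domain, the boundary condition or the other fields present.
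\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Critical site percolation on the triangular lattice is conformally invariant in the scaling limit. This was proved for crossing probabilities by Smirnov \cite{Smi01} and for the collection of all interfaces by Camia and Newman \cite{CN06}. To compare the model with conformal field theory (CFT) one needs correlation functions, and Aizenman \cite{Aiz98} proposed to use the probabilities that given points lie in the same cluster. Camia \cite{Cam24} showed that these have conformally covariant scaling limits, and that certain sums of them are the correlation functions of a spin field of dimension $5/48$.

Covariance is only the first of the assumptions on which CFT rests. The theory owes its predictive power to a second one, the operator product expansion (OPE) \cite{BPZ84}. This says that a product of fields at nearby points can be replaced by a series of fields at a single point. The conformal weights of these fields form the spectrum of the theory. For the Potts model, and hence for percolation, the spectrum was predicted in 1987 by Di Francesco, Saleur and Zuber \cite{DFSZ87}; see \cite{JRS23} for the form used here. An OPE with this spectrum is the starting assumption of the bootstrap approach to connection probabilities \cite{JS19,HJS20}.

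The first terms of the OPE of two spin fields were discussed heuristically in \cite[Section 2.3]{Cam24}. Camia and Feng \cite{CF24} determined these terms rigorously, up to scaling dimension $5/4$, and found that they contain a logarithm. They later constructed the corresponding pair of fields \cite{CF25}. Several functions of few points are also known exactly. The three-point constant was computed in \cite{ACSW}, and the boundary four-point functions in \cite{Cai26}. Formulas for two-point functions in the disk are derived in \cite{JSW26,CJSW26}, and a formula for bulk four-point functions of loop models is proposed in \cite{CJJ26}. For a general number of points, to our knowledge, even the smoothness of connection probabilities has not been established.

In this article we prove analyticity and the OPE, to all orders and for any number of points, and we show that only the predicted weights occur. The coefficients of the expansion are correlation functions of local fields, and products of these fields can be expanded in turn. No exact formula for a correlation function is needed.

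The proof of analyticity starts from a simple observation. A change of conformal structure inside a small disk has no effect on connections if the disk is surrounded by an open circuit. We move the points by making such changes in $N$ disks, and independence gives a gain that is exponential in $N$. This is in the spirit of Beurling's characterization of analytic functions by finite differences \cite{Beu70}. Localized deformations were used in \cite{DRC06} to identify the stress-energy tensor for SLE.

For the OPE we explore percolation from the boundary towards the merging points, which leads to a transfer operator with discrete spectrum. Its eigenvalues come from two sources. One is the diffusion used by Lawler, Schramm and Werner \cite{LSW02} to compute the one-arm exponent. The other is the Calogero--Sutherland operator, whose relation to bulk dimensions and spins was found by Cardy and Doyon \cite{Car04,DC07}. Our definition of a field borrows from the polynomial SLE martingales of \cite{BB03} and from the use of local coordinates in \cite{KM13}.

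\subsection{Definitions and main results}

Let $P^a$ be the law of critical site percolation on the triangular lattice of mesh $a$, whose vertices we identify with hexagons. We write $B_\rho(x)$ for the disk of radius $\rho$ centered at $x$, with $B_\rho=B_\rho(0)$ and $\D=B_1$. We set $\pi_a=P^a(0\leftrightarrow\partial\D)$ and $\N=\{0,1,\dots\}$.

A \emph{polygon} $\Omega$ is a simply connected domain, different from $\C$, with $2r$ marked boundary points (prime ends) that divide the boundary into alternately open and closed arcs. If $r=0$, the boundary is entirely open or entirely closed. We also allow $\Omega=\C$, which has no arcs.

Let $A$ be a finite set of \emph{labels} and let $x_i$, $i\in A$, be distinct points of $\Omega$. Open paths induce a partition of the set formed by the labels and the open arcs, where each open arc counts as a connected set. We retain only the partitions in which no label is a singleton. Their probabilities, multiplied by $\pi_a^{-|A|}$, form a vector that we denote by $\langle\prod_{i}\sigma(x_i)\rangle^a_\Omega$. We write $|\cdot|$ for the $\ell^1$ norm of such vectors. The limit
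\[
\Big\langle\prod_{i\in A}\sigma(x_i)\Big\rangle_\Omega=\lim_{a\to0}\Big\langle\prod_{i\in A}\sigma(x_i)\Big\rangle^a_\Omega
\]
exists and is conformally covariant (Proposition \ref{prop:limit}); for unbounded polygons we define it by covariance. In the plane, or with closed boundary, the component with a single block is the connection probability $P_n$ or $P_{D,n}$ of \cite{Cam24}. The sum of the components whose blocks are all even is the spin correlation function of that paper.

\begin{theorem}\label{thm:analytic}
For every $\Omega$ and $n$, the function $\langle\sigma(x_1)\cdots\sigma(x_n)\rangle_\Omega$ is real analytic on the set of $n$-tuples of distinct points.
\end{theorem}

To describe its behavior when points merge, let
\[
\Delta_{r,s}=\frac{(2r-3s)^2-1}{24}.
\]
The predicted weights $(h,\hb)$ of the primary fields form the set
\begin{align*}
\cS_0={}&\{(\Delta_{1,s},\Delta_{1,s}):s\in1+\N\}\cup\{(\Delta_{0,s},\Delta_{0,s}):s\in\tfrac12+\N\}\\
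&\cup\{(\Delta_{r,s},\Delta_{r,-s}):r\in2+\N,\ s\in\tfrac1r\Z\}.
\end{align*}
We put $\cS=\cS_0+\N^2$. The number $h+\hb\ge0$ is the \emph{dimension} and $h-\hb\in\Z$ is the \emph{spin}. Only finitely many elements of $\cS$ have dimension below a given bound. For $q\ne0$ we write $q^h\bar q^{\hb}=|q|^{h+\hb}(q/|q|)^{h-\hb}$.

\begin{theorem}\label{thm:expansion}
Let $x,x_{k+1},\dots,x_n$ be distinct points of $\Omega$, and let $y_1,\dots,y_k\in\C$ be distinct. There are vector-valued polynomials $p_{h,\hb}$ such that, for every $X$, as $q\to0$ in $\C$,
\[
|q|^{5k/48}\Big\langle\prod_{i\le k}\sigma(x+qy_i)\prod_{i>k}\sigma(x_i)\Big\rangle_\Omega
=\sum_{\substack{(h,\hb)\in\cS\\ h+\hb\le X}}q^h\bar q^{\hb}\,p_{h,\hb}(\log|q|)+o(|q|^X).
\]
\end{theorem}

For example, the only dimensions below $2$ that can occur are
\[
0,\quad \tfrac5{48},\quad 1,\quad \tfrac{53}{48},\quad \tfrac54,\quad \tfrac{23}{16},\quad \tfrac{77}{48}.
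\]
All exponents are rational. In particular the backbone exponent, which is transcendental \cite{NQSZ}, appears in no connection probability at any order.

We now define the fields behind this expansion. A \emph{spin polynomial} with label set $A$ is a finite linear combination $u$ of formal products $\prod_{i\in A}\sigma(x_i)$ at distinct points. A conformal map $\phi$ acts linearly by
\[
\phi_*\prod_i\sigma(x_i)=\prod_i|\phi'(x_i)|^{5/48}\sigma(\phi(x_i)).
\]
An \emph{environment} is a pair $(\phi,\theta)$, where $\phi$ is a conformal germ at $0$ with $\phi(0)=0$ and $\theta$ is a boundary condition that makes $\D$ a polygon. We regard $u$ as the function $u(\phi,\theta)=\langle\phi_*u\rangle_{\D,\theta}$ of the environment. If the points of $u$ lie in $B_\rho$, we set
\[
\|u\|_\rho=\sup\{|u(\phi,\theta)|:\ \phi:B_\rho\to\D\text{ univalent},\ \phi(0)=0,\ \theta\text{ arbitrary}\}.
\]
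This measures the largest effect of $u$ that can be seen from outside $B_\rho$. It is nonincreasing in $\rho$.

A \emph{field} with label set $A$ is a vector-valued function $v$ of the environment with the following two properties.
\begin{itemize}
\item[(F1)] Writing $\phi(z)=b(z+b_2z^2+b_3z^3+\cdots)$, the function $v$ is a finite sum of terms $b^h\bar b^{\hb}\,p(\log|b|,b_2,\bar b_2,\dots,b_d,\bar b_d)\,g(\theta)$, with $p$ a polynomial, $h,\hb\in\R$ and $h-\hb\in\Z$.
\item[(F2)] There are spin polynomials $u_n$ with label set $A$, whose points tend to $0$, such that $\|u_n-v\|_\rho\to0$ for every $\rho>0$.
\end{itemize}
A field has \emph{weight} $(h,\hb)$ if $v(\phi(q\,\cdot),\theta)$ equals $q^h\bar q^{\hb}$ times a polynomial in $\log|q|$. For example, $\sigma=\sigma(0)$ is a field of weight $(5/96,5/96)$. Let $\cV^A$ be the space of fields with label set $A$, and let $\cV^A_{h,\hb}$ be the subspace of weight $(h,\hb)$.

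Since a field need not be primary, it is inserted in a local coordinate, that is, a conformal germ $\zeta$ at $0$. We call $\zeta(0)$ its base point. For fields $v_1,\dots,v_k$ with disjoint label sets, and germs $\zeta_1,\dots,\zeta_k$ with distinct base points in $\Omega$, we set
\begin{equation}\label{eq:corr}
\langle v_1(\zeta_1)\cdots v_k(\zeta_k)\rangle_\Omega=\lim_{n\to\infty}\Big\langle\prod_{l}\zeta_{l*}u_{l,n}\Big\rangle_\Omega,
\end{equation}
where $u_{l,n}$ approximates $v_l$ as in (F2). Our main result is the following.

\begin{theorem}\label{thm:main}
\emph{(a)} The limit \eqref{eq:corr} exists and is independent of the approximation. It is a real analytic function of finitely many Taylor coefficients of the $\zeta_l$. It is unchanged when a conformal map is applied to $\Omega$ and to all the $\zeta_l$.

\emph{(b)} For every $A$ we have $\cV^A=\bigoplus_{(h,\hb)\in\cS}\cV^A_{h,\hb}$, and each $\cV^A_{h,\hb}$ is finite dimensional.

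\emph{(c)} Let $v_1,\dots,v_k$ be fields whose label sets partition $A$, and let $\zeta_1,\dots,\zeta_k$ be germs with distinct base points in $\C$. There are fields $v_{h,\hb,j}\in\cV^A_{h,\hb}$, finitely many for each weight, such that
\begin{equation}\label{eq:OPE}
\Big\langle\prod_{l=1}^k v_l(\omega\circ q\zeta_l)\;Y\Big\rangle_\Omega
=\sum_{\substack{(h,\hb)\in\cS\\ h+\hb\le X}}\sum_j q^h\bar q^{\hb}(\log|q|)^j\,\langle v_{h,\hb,j}(\omega)\,Y\rangle_\Omega+o(|q|^X)
\end{equation}
as $q\to0$. This holds for every $X$, every $\Omega$, every germ $\omega$ based in $\Omega$, and every product $Y$ of fields inserted at other points.
\end{theorem}

Theorems \ref{thm:analytic} and \ref{thm:expansion} are the special cases of (a) and (c) in which all the given fields are copies of $\sigma$ and all the germs are translations.

\begin{remark}
The expansion \eqref{eq:OPE} is asymptotic. We do not prove that the infinite series converges, nor do we compute its coefficients or decide which of them vanish. The logarithms cannot be omitted, by \cite[Theorem 1.1]{CF24}; the one found there corresponds to the coincidence $\Delta_{1,2}=\Delta_{2,0}=5/8$.
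\end{remark}

Section \ref{sec:polygons} contains the percolation estimates. Part (a) of Theorem \ref{thm:main} is proved in Section \ref{sec:analytic}, and parts (b) and (c) in Section \ref{sec:OPE}.

\section{Connection probabilities in polygons}\label{sec:polygons}

\subsection{Scaling limit and conformal covariance}

We use the FKG and BK inequalities, and the RSW estimates in their conformally invariant form: a lattice quadrilateral of bounded extremal length is crossed with probability bounded below (see \cite{KS17}). In the scaling limit, the probability of an arm from scale $\eps$ to scale $1$ in a half-plane is $O(\eps^{1/3})$ by Cardy's formula, and the half-plane three-arm exponent is $2$ \cite{Smi01,SW01}. We also use the limit \cite{LSW02,GPS13}
\begin{equation}\label{eq:onearm}
\lim_{a\to0}\pi_a^{-1}P^a(0\leftrightarrow\partial B_\eps)=\eps^{-5/48}.
\end{equation}
Every retained partition forces an open arm from each $x_i$. Hence the normalized contribution of an event that depends only on hexagons away from the $x_i$ is at most a constant times its probability. For the same reason, \eqref{eq:onearm} and Koebe's theorem show that $\|u\|_\rho<\infty$.

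A \emph{crossing event} is a Boolean combination of finitely many events of the following form: two given boundary arcs of a compact region with piecewise analytic boundary are joined in that region by a path of a given color. The regions need not be simply connected. We call their union the support of the event.

\begin{lemma}\label{lem:invariance}
The probability of a crossing event $E$ has a limit $P(E)$ as $a\to0$. If $f$ is conformal and injective near the support of $E$, then $P(f(E))=P(E)$.
\end{lemma}

\begin{proof}
Such events are continuity events for the quad-crossing scaling limit, which exists and is conformally invariant in simply connected domains; see \cite{CN06}, \cite[Section 5]{SS11} and \cite[Section 2]{GPS13}. It remains to treat a map $f:U\to V$ between finitely connected smooth domains. Cut $V$ along a finite union $\Sigma$ of smooth arcs, so that $V\setminus\Sigma$ is simply connected. The scaling limit in $V$ and the image of the scaling limit in $U$ have the same law in $V\setminus\Sigma$.

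Each quad of $V$ lies in a simply connected $W\subset V$, where the two laws also agree. The factorization theorem of \cite{SS11} says that the configuration in $W$ is almost surely determined by its restriction to $W\setminus\Sigma$. So the crossing of the quad is the same function of the configuration in $V\setminus\Sigma$ under both laws, and the laws are equal.
\end{proof}

We need the main theorem of \cite{Cam24} with marked boundary points, and in the rough domains produced by explorations. Lattice polygons $\Omega^a$ are said to converge to $\Omega$ if their uniformizing maps $\psi_a:\D\to\Omega^a$ converge locally uniformly to one for $\Omega$, and the preimages of the marked points converge to those for $\Omega$.

\begin{proposition}\label{prop:limit}
Let $u$ be a spin polynomial.

\emph{(a)} If uniformly bounded lattice polygons $\Omega^a$ converge to $\Omega$, then $\langle u\rangle^a_{\Omega^a}$ has a limit $\langle u\rangle_\Omega$. It is continuous in the points and in the polygon, and $\langle\phi_*u\rangle_{\phi(\Omega)}=\langle u\rangle_\Omega$ for conformal $\phi$. The limit also exists in $\C$.

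\emph{(b)} Let $\Omega$ be $\C$ or have an analytic Jordan boundary, and let $E$ be a crossing event supported away from the points. The contribution of $E$ to $\langle u\rangle^a_\Omega$ has a limit $\langle u;E\rangle_\Omega$. Let $K\subset\Omega$ be a finite union of analytic Jordan domains that avoid the support of $E$. Suppose that on $E$ each of them is surrounded by an open circuit that surrounds none of the points. If $f$ is a homeomorphism that is conformal near $\overline\Omega\setminus K$, then $\langle f_*u;f(E)\rangle_{f(\Omega)}=\langle u;E\rangle_\Omega$.
\end{proposition}

\begin{proof}
We may take $u=\prod_i\sigma(x_i)$. Suppose first that the boundary is analytic; here we follow \cite[Section 2.2]{Cam24}. Take $\eta\ll\eta'\ll\eps$ and condition on the events $x_i\leftrightarrow\partial B_\eps(x_i)$. By FKG and RSW, with conditional probability close to one each annulus $B_\eps(x_i)\setminus B_{\eta'}(x_i)$ contains an open circuit. In that case the partition does not change if the disks $B_{\eta'}(x_i)$ are declared open.

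By the coupling in \cite[Lemma 2.1]{Cam24}, conditioning instead on $\partial B_\eta(x_i)\leftrightarrow\partial B_\eps(x_i)$ changes the law outside these disks by a total variation distance that vanishes as $a\to0$ and then $\eta\to0$. Thus $\langle u;E\rangle_\Omega$ exists. It equals $\eps^{-5|A|/48}$ times a limit of ratios of probabilities of crossing events. Under the hypothesis of (b), these events can be taken with support outside $K$, since an open path through $K$ can be rerouted along the circuits.

The same argument applies to the images of the disks under $f$. By \eqref{eq:onearm} and monotonicity, the factor attached to the $i$th point is then $(\eps|f'(x_i)|)^{-5/48}(1+O(\eps))$. Lemma \ref{lem:invariance} and the limit $\eps\to0$ give (b). The plane is obtained from large disks by RSW.

For general $\Omega^a$, consider $\Omega^a_\eta=\psi_a(B_{1-\eta})$, with marked points at the same angles. These polygons converge smoothly to an analytic one. It suffices to show that the partitions in $\Omega^a$ and $\Omega^a_\eta$ agree on an event that depends only on hexagons near the boundary, and whose probability tends to one as $a\to0$ and then $\eta\to0$.

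Measure distances in $\D$, and fix small numbers $\delta'\ll\delta$. With high probability the following hold.
\begin{itemize}
\item[(i)] No monochromatic path goes from distance $3\delta'$ to distance $\delta$ of a marked point.
\item[(ii)] Every monochromatic path in $\Omega^a_\eta$ of diameter at least $\delta'$ that ends on $\partial\Omega^a_\eta$ is joined in its own color to $\partial\Omega^a$, within distance $\delta'$ of its endpoint.
\end{itemize}
Property (i) is RSW. Property (ii) is the usual argument for extending arms (see \cite[Section 4]{Nol08}). Cover $\partial\Omega^a_\eta$ by finitely many half-disks of size comparable to $\delta'$. In each, explore the successive leftmost disjoint crossings of a given color from the round side to the middle of the diameter. Their number is tight, and every crossing meets one of them. When a crossing is found, its right side and the strip $\Omega^a\setminus\Omega^a_\eta$ are unexplored. RSW in the order $\log(\delta'/\eta)$ half-annuli around its endpoint then joins it to $\partial\Omega^a$ with high probability.

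In $\Omega^a_\eta$, connections are witnessed by macroscopic open paths. Disconnections are witnessed by closed circuits, or by macroscopic closed paths with both ends on closed arcs. Under (i) and (ii) all these paths extend to the corresponding arcs of $\Omega^a$, so the partitions agree. This proves convergence and covariance. Continuity follows because convergence holds along all approximating sequences of polygons and points.
\end{proof}

\subsection{Locality and correlation functions of fields}

A \emph{gluing map} is a linear map that sends each partition to a partition or to zero. It is an $\ell^1$ contraction. Let $R^a_1,\dots,R^a_k\subset\Omega$ be well separated, simply connected lattice domains, and let $u_l$ have its points in $R^a_l$. The configuration outside these domains gives each of them a boundary condition. It also determines the full partition as a function of the partitions inside. Therefore
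\begin{equation}\label{eq:gluing}
\Big\langle\prod_lu_l\Big\rangle^a_\Omega=\E\Big[\Gamma\Big(\bigotimes_l\langle u_l\rangle^a_{R^a_l}\Big)\Big],
\end{equation}
where the gluing map $\Gamma$ depends only on the outside configuration.

The next lemma bounds the factors in \eqref{eq:gluing} without losing the cancellations between the terms of $u_l$. We write $\|u\|_{\rho,M}$ for the supremum defining $\|u\|_\rho$, restricted to boundary conditions with $r\le M$.

\begin{lemma}\label{lem:locality}
Let $u,u_1,\dots,u_k$ be spin polynomials with points in $B_\rho$. Let $\zeta_l:B_{2\rho}\to\Omega$ be univalent maps with disjoint images. If $E$ is the sure event, or a crossing event as in Proposition \ref{prop:limit}(b) supported outside these images, then
\begin{equation}\label{eq:locality}
\Big|\Big\langle\prod_l\zeta_{l*}u_l;E\Big\rangle_\Omega\Big|\le P(E)\prod_l\|u_l\|_\rho.
\end{equation}
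Moreover, there is a universal $p_0<1$ such that, for all $M\ge1$,
\begin{equation}\label{eq:truncation}
\|u\|_{e\rho}\le\|u\|_{\rho,M}+p_0^M\|u\|_\rho.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho<\rho_1<\rho_2$, let $\zeta$ be univalent near $\overline B_{\rho_2}$, and let $R^a$ approximate $\zeta(B_{\rho_2})$. We claim that
\begin{equation}\label{eq:claim}
\limsup_{a\to0}\ \sup|\langle\zeta_*u\rangle^a_{R^a}|\le\|u\|_\rho,
\end{equation}
where the supremum is over all colorings of $\partial R^a$. Together with \eqref{eq:gluing}, this gives \eqref{eq:locality}.

Follow every interface that starts on $\partial R^a$ until it returns to $\partial R^a$ or reaches $\zeta(\partial B_{\rho_1})$. The unexplored component containing $\zeta(B_\rho)$ is a lattice polygon $\Omega^a$. Its marked points are the tips of the $2r$ interfaces of the second kind. As in \eqref{eq:gluing},
\[
|\langle\zeta_*u\rangle^a_{R^a}|\le\E\,|\langle\zeta_*u\rangle^a_{\Omega^a}|,
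\]
and the integrand is bounded uniformly in $a$.

The interfaces yield $r$ disjoint open crossings of a fixed annulus. By the BK inequality, $r>M$ has limiting probability at most $p_0^M$, where $p_0<1$ depends only on $\rho_2/\rho_1$. By the half-plane three-arm estimate, the tips are at distance at least $\eta$ from each other, with probability tending to one as $\eta\to0$. In that case every arc has harmonic measure from $\zeta(0)$ bounded below in terms of $\eta$.

Every sequence of such polygons with $r\le M$ has a convergent subsequence. By Proposition \ref{prop:limit}, the corresponding limit of $\langle\zeta_*u\rangle^a_{\Omega^a}$ is $u(\psi^{-1}\circ\zeta,\theta)$, where $\psi$ uniformizes the limiting polygon and $\psi(0)=\zeta(0)$. Its norm is at most $\|u\|_{\rho,M}$. Letting $\eta\to0$ and $M\to\infty$ proves \eqref{eq:claim}.

For \eqref{eq:truncation}, take $\rho_1=3\rho/2$ and $\rho_2=2\rho$, and keep $M$ fixed. On the event $r>M$, condition also on everything outside $\zeta(B_{5\rho/4})$ and use \eqref{eq:claim}.
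\end{proof}

\begin{corollary}\label{cor:fields}
The limit \eqref{eq:corr} exists, is independent of the approximation and is conformally invariant. It depends only on the $d$-jets of the $\zeta_l$, with $d\ge1$ as in \emph{(F1)}, and is continuous in these jets and in the marked points. Proposition \ref{prop:limit}(b) and Lemma \ref{lem:locality} hold for fields.
\end{corollary}

\begin{proof}
By multilinearity and \eqref{eq:locality}, the sequence in \eqref{eq:corr} is Cauchy, locally uniformly in the germs and uniformly in the boundary condition. This gives everything except the dependence on jets. If $\zeta$ and $\tilde\zeta$ have the same $d$-jet, then $\tilde\zeta=\zeta\circ f$ with $f(z)=z+O(z^{d+1})$. By (F1), $v(\phi\circ f,\theta)=v(\phi,\theta)$. Hence $f_*u_n$ is another approximating sequence for $v$, and $\tilde\zeta_*u_n=\zeta_*f_*u_n$ gives the same limit as $\zeta_*u_n$.
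\end{proof}

From now on we fix fields $v_1,\dots,v_k$ and write $\zeta=(\zeta_1,\dots,\zeta_k)$ for the tuple of $d$-jets. It ranges over an open set $\mathcal J\subset\C^{k(d+1)}$. We put
\[
U(\zeta;\theta)=\langle v_1(\zeta_1)\cdots v_k(\zeta_k)\rangle_{\D,\theta}.
\]
Boundary conditions with $r\ge1$ are parametrized by the chamber
\[
\cW_r=\{\theta_1<\dots<\theta_{2r}<\theta_1+2\pi\},
\]
taken modulo a simultaneous shift by $2\pi$. The arcs $(\theta_{2i-1},\theta_{2i})$ are open. For $r=1$ we use the coordinates $\alpha=(\theta_1+\theta_2)/2$ and $\gamma=\theta_2-\theta_1$, and we let $\Gamma_0$ be the gluing map that removes the open arc from its block. It is a projection.

The next lemma describes $U$ at the walls of the chambers. The exponent $2/3$ in part (b) will produce a reflecting boundary condition.

\begin{lemma}\label{lem:walls}
The following hold locally uniformly for $\zeta$ with base points in $B_{1/2}$.

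\emph{(a)} Let $r\ge2$. If exactly one arc shrinks to a point, then $U(\zeta;\theta)\to\Gamma U(\zeta;\theta')$. Here $\theta'$ is the boundary condition without that arc, and the gluing map $\Gamma$ depends only on which arc shrinks.

\emph{(b)} Let $r=1$. Let $U^1$ be the function for open boundary, and let $U^0$ be the function for closed boundary with a singleton arc added to every partition. Then $U\to U^0$ as $\gamma\to0$, and
\[
\Gamma_0U-U^0=O(\gamma^{2/3}),\qquad U-U^1=O((2\pi-\gamma)^{2/3}).
\]
\end{lemma}

\begin{proof}
Use the same configuration for the two boundary conditions being compared. If the gluing maps in \eqref{eq:gluing} agree outside an event $E$ that depends only on hexagons outside $B_{3/4}$, then \eqref{eq:claim} bounds the difference by $C\limsup_aP^a(E)$.

By RSW, a short open arc is isolated by a closed half-circuit with high probability. A short closed arc is bridged by an open half-circuit with high probability. This proves (a) and the convergence to $U^0$.

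A short open arc changes the connections among the labels only if two disjoint open arms leave it. A short closed arc changes the partition only if it is not bridged and an open arm leaves it, so that there is an arm of each color. By BK in the first case and FKG in the second, the probability is at most a constant times the square of the half-plane one-arm probability.
\end{proof}

\section{Analyticity}\label{sec:analytic}

\subsection{A criterion for analyticity}

In the lemma below, $H$ is a function of the moduli, and $\eps_1,\dots,\eps_N$ are the amplitudes of $N$ local deformations. Each deformation moves the moduli by order $1/N$. Condition (iii) says that each one goes unnoticed with probability $1-p$, independently of the others. The idea is to average a localized Fourier transform of $H$ over the $\eps_j$. Every unnoticed deformation then contributes an oscillating factor, and the product of these factors is exponentially small.

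\begin{lemma}\label{lem:criterion}
Let $H$ be a continuous function on a ball around $0$ in $\R^L$, with $|H|\le C_0$. Let $0<p<1$. Suppose that for every $N\ge N_0$ there is a holomorphic map
\[
\Psi:\{y\in\C^L:|y|<c_0\}\times\{\eps\in\C^N:\|\eps\|_\infty<c_0\}\to\C^L,
\]
bounded by $C_0$ and real on real arguments, with the following properties.
\begin{itemize}
\item[(i)] $\Psi(y,0)=y$ and $\partial_{\eps_j}\Psi(0,0)=e_j/N$, where $|e_j|\le C_0$.
\item[(ii)] $N^{-1}\sum_j(\xi\cdot e_j)^2\ge c_0|\xi|^2$ for all $\xi\in\R^L$.
\item[(iii)] For real arguments, $H(\Psi(y,\eps))=\sum_{T\subset\{1,\dots,N\}}Z_T$, where $Z_T$ is a measurable function of $y$ and $(\eps_j)_{j\in T}$ only, and $|Z_T|\le C_0\,p^{|T|}(1-p)^{N-|T|}$.
\end{itemize}
Then $H$ extends to a bounded holomorphic function on a ball around $0$ in $\C^L$. The radius and the bound depend only on $L,N_0,c_0,C_0,p$.
\end{lemma}

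\begin{proof}
We will choose small numbers $\rho\gg\kappa\gg\beta\gg\rho'$, in this order. Constants $C$ do not depend on them. Let
\[
\Phi(z,\xi)=\Big(1+i\beta\frac{z\cdot\xi}{|\xi|}\Big)e^{i\xi\cdot z-\beta|\xi|z\cdot z},\qquad
I(x,\xi)=\int_{|y|<\rho/2}H(y)\Phi(x-y,\xi)\,dy.
\]
The deformation $\xi\mapsto\xi+i\beta|\xi|z$ in the Fourier inversion formula gives the standard identity $(2\pi)^{-L}\int\Phi(z,\xi)\,d\xi=\delta_0(z)$; see \cite[Section 9.6]{Hor}. It therefore suffices to show that $I(x,\xi)$ decays exponentially in $|\xi|$, uniformly for complex $|x|<\rho'$. The extension is then $(2\pi)^{-L}\int I(x,\xi)\,d\xi$.

Fix a large $\xi$ and put $N=\lfloor\beta|\xi|\rfloor$. By Cauchy's estimates, $\Psi-y$ and $\partial_y\Psi-\mathrm{Id}$ are $O(\|\eps\|_\infty)$. For real $\|\eps\|_\infty\le\kappa$, the map $y\mapsto\Psi(y,\eps)$ is thus a diffeomorphism from $\{|y|<\rho\}$ onto a set containing $\{|y|\le\rho/2\}$. On the rest of this set, $|\Phi(x-y,\xi)|\le Ce^{-N\rho^2/8}$. Hence
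\begin{equation}\label{eq:I}
I(x,\xi)=\sum_T\int_{|y|<\rho}Z_T\,\Phi(x-\Psi,\xi)\det\partial_y\Psi\,dy+O(e^{-N\rho^2/8}).
\end{equation}

Take $\eps_j=\kappa\sin(\eta_j/\kappa)$, where the $\eta_j$ are independent centered Gaussian variables of variance $\beta^2$, and average \eqref{eq:I}. Set $s_j=\beta\,\xi\cdot e_j/N$. Then $|s_j|\le C$ and $\sum_js_j^2\ge c_0N$. In the term indexed by $T$, the integrand is holomorphic in the variables $\eta_j$ with $j\notin T$. We shift their contours by $-i\beta s_j$. This multiplies the modulus of the Gaussian density by $\prod_{j\notin T}e^{s_j^2/2}$.

Let $\eps'$ be the shifted value of $\eps$. We have $\|\eps'-\eps\|_\infty\le C\beta$ and
\[
\eps'_j-\eps_j=-i\beta s_j+O\big(\beta(|\eta_j|+\beta)/\kappa\big),\qquad j\notin T.
\]
The remainder $\Psi-y-N^{-1}\sum_j\eps_je_j$ is $O(\rho^2)$ for $|y|,\|\eps\|_\infty\le3\rho$, by (i) and the Schwarz lemma. By Cauchy's estimate, it changes by $O(\rho\beta)$ between $\eps$ and $\eps'$. Since $\Psi(y,\eps)$ is real and $\beta|\xi|\le2N$, we obtain $|\Im\Psi(y,\eps')|\le C\beta$ and
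\[
\xi\cdot\Im\Psi(y,\eps')\le-\sum_{j\notin T}s_j^2+CN\rho+\frac C\kappa\sum_j(|\eta_j|+\beta).
\]
Also,
\[
|\Phi(x-\Psi,\xi)|\le C\exp\big(\xi\cdot\Im\Psi+|\xi|\rho'+\beta|\xi|\,|\Im(x-\Psi)|^2\big).
\]
Integrating over $\eta$ and $y$ and summing over $T$, we bound the main term of \eqref{eq:I} by
\[
Ce^{CN(\rho+\beta/\kappa+\rho'/\beta)}\prod_{j=1}^N\big(p+(1-p)e^{-s_j^2/2}\big).
\]
The product is at most $e^{-c_1N}$, with $c_1>0$ independent of the four small parameters. We choose them so that the bound is $O(e^{-c_1N/2})$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:analytic} and \ref{thm:main}(a)}

By Corollary \ref{cor:fields}, both results follow from the next proposition. We will need its uniformity statement in Section \ref{sec:OPE}.

\begin{proposition}\label{prop:analytic}
The correlation functions in the plane are real analytic in $\zeta$. For each $r\ge0$, the function $U(\zeta;\theta)$ is jointly real analytic in $\zeta$ and the marked points. Each of its $\zeta$-derivatives is bounded, locally uniformly in $\zeta$ and uniformly over all $\theta$ with $2r$ marked points.
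\end{proposition}

\begin{proof}
We start with the disk. By compactness and M\"obius invariance, we may work in the upper half-plane $\mathbb H$, with marked points $t_1<\dots<t_{2r}$ in a fixed bounded interval. They may be arbitrarily close to each other. Fix jets $\zeta^0_l$ based at $z_l\in\mathbb H$, and let
\[
Q(z)=\prod_i(z-t_i)\prod_l\big((z-z_l)(z-\bar z_l)\big)^{d+1},\qquad L=\deg Q.
\]
Identify $\R^L$ with the real polynomials $y$ of degree less than $L$, and put $f_y=\mathrm{id}+y$. For small $y$, let $H(y)$ be the correlation function with jets $f_y\circ\zeta^0_l$ and marked points $f_y(t_i)$.

By Hermite interpolation, $y$ is a coordinate on the space of jets and marked points. The $y$ that produces given jets and fixes every $t_i$ depends real-linearly on $\zeta-\zeta^0$, with norm bounded uniformly in the $t_i$. It therefore suffices to verify the hypotheses of Lemma \ref{lem:criterion}, with constants that do not depend on the $t_i$.

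Fix a closed square $S\subset\mathbb H$ that avoids the $z_l$. Divide it into $\lceil\sqrt N\rceil^2$ equal cells, and let $w_1,\dots,w_N$ be the centers of $N$ of them. Choose $\delta=c/\sqrt N$ so that the closed disks $\overline B_{3\delta}(w_j)$ lie inside their cells. Let $F_\eps(z)=z+O(1/z)$ be the quasiconformal homeomorphism of $\C$ whose Beltrami coefficient is $\eps_j$ on $B_\delta(w_j)\cup B_\delta(\bar w_j)$, and zero elsewhere.

The map $F_\eps$ is holomorphic in $\eps$ \cite{AB60}. It is locally bounded, uniformly in $N$, because it is a normalized univalent map outside a fixed disk. For real $\eps$ it commutes with conjugation. Outside the disks it is conformal, and
\[
\partial_{\eps_j}F_\eps(z)\big|_{\eps=0}=\frac{\delta^2}{z-w_j}+\frac{\delta^2}{z-\bar w_j}.
\]
Define $\Psi(y,\eps)$ as the remainder of $F_\eps\circ f_y-\mathrm{id}$ modulo $Q$, that is, its Hermite interpolation polynomial at the roots of $Q$. The contour integral formula for this remainder shows that $\Psi$ is holomorphic and uniformly bounded, and that (i) holds.

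To check (ii), extend $\xi\ne0$ to a complex linear form. Then $\xi\cdot e_j=2c^2\Re R(w_j)$, where
\[
R(w)=\xi\big((z-w)^{-1}\bmod Q\big)=-\sum_{n\ge0}\xi(z^n\bmod Q)\,w^{-n-1}
\]
and the series converges for large $w$. The function $R$ is rational and not constant, so $\int_S(\Re R)^2>0$. This remains true when some of the $t_i$ coincide. Compactness and convergence of Riemann sums give (ii).

For real $y$ and $\eps$, $H(\Psi(y,\eps))$ is the correlation function with germs $F_\eps\circ f_y\circ\zeta^0_l$ and marked points $F_\eps(f_y(t_i))$. Let $E_T$ be the event that the annulus $F_\eps(B_{3\delta}(w_j)\setminus B_{2\delta}(w_j))$ contains an open circuit exactly when $j\notin T$. Let $Z_T$ be the contribution of $E_T$, defined after mapping $\mathbb H$ to $\D$. By Lemma \ref{lem:invariance}, RSW and independence, $P(E_T)=p^{|T|}(1-p)^{N-|T|}$ for a universal $p\in(0,1)$. The bound on $Z_T$ follows from \eqref{eq:locality}.

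Suppose that $\eps$ and $\eps'$ agree on $T$. Then $F_{\eps'}\circ F_\eps^{-1}$ is conformal outside the images of the closed disks of radius $\delta$ with $j\notin T$. On $E_T$ each of those in $\mathbb H$ is surrounded by an open circuit. Proposition \ref{prop:limit}(b) shows that $Z_T$ is the same for $\eps$ and $\eps'$. This proves (iii).

In the plane, use complex polynomials modulo $\prod_l(z-z_l)^{d+1}$ and omit the reflected disks. Every real linear form on this space is the real part of a complex one, so the same proof applies.
\end{proof}

\section{The operator product expansion}\label{sec:OPE}

\subsection{Exploration and the transfer operator}

Let $\ell_n$ be the holomorphic vector field on $\mathcal J$ that generates $\zeta_l\mapsto\zeta_l+\eps\zeta_l^{n+1}$ for all $l$ simultaneously, and let $\bar\ell_n$ be its conjugate. On $\cW_r$ define
\[
\cD_i=3\partial_{\theta_i}^2+\sum_{j\ne i}\cot\Big(\frac{\theta_j-\theta_i}2\Big)\partial_{\theta_j},\qquad
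\cD=\frac1{2r}\sum_{i=1}^{2r}\cD_i.
\]

\begin{lemma}\label{lem:BPZ}
For every $i$,
\begin{equation}\label{eq:BPZ}
\Big(\cD_i+\ell_0+\bar\ell_0+2\sum_{n\ge1}\big(e^{-\mathrm in\theta_i}\ell_n+e^{\mathrm in\theta_i}\bar\ell_n\big)\Big)U=0.
\end{equation}
\end{lemma}

\begin{proof}
Explore the interface from the $i$th marked point until it leaves a small neighborhood of that point. It converges to SLE$_6$, together with its driving function \cite{Smi01,CN07,KS17}. By locality \cite{LSW01}, we may view it as a radial SLE$_6$, with Loewner maps $g_s$, stopped at a time $\tau$. The Markov property of percolation and Proposition \ref{prop:limit} give $U(\zeta;\theta)=\E\,U(g_\tau\circ\zeta;\theta(\tau))$. This holds first for spin polynomials and then for fields, by uniform convergence. The operator in \eqref{eq:BPZ} is the generator of $(g_s\circ\zeta,\theta(s))$. Since $U$ is smooth, It\^o's formula gives the result when the neighborhood shrinks.
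\end{proof}

We now grow all the interfaces at once. For $r\ge2$, let $\theta(s)$ be the diffusion with generator $\cD$, run until the first time $\tau$ at which two points collide. This is a circular Dyson Brownian motion \cite{CL01}, and we need two facts about it.

First, since $\cot$ is decreasing on $(0,\pi)$, each gap is dominated by a Bessel process of dimension $5/3$, up to a linear time change. Hence
\begin{equation}\label{eq:survival}
\mathbb P_\theta(\tau>1)\to0\quad\text{uniformly as the smallest gap of $\theta$ tends to $0$.}
\end{equation}
Second, only one gap vanishes at time $\tau$ \cite{CL07}. Indeed, near a face of codimension at least two, the distance to that face is a Bessel process of dimension greater than two, up to a bounded drift and a linear time change.

At time $\tau$ we delete the colliding pair and continue in $\cW_{r-1}$. For $r=1$,
\[
\cD=3\partial_\gamma^2+\cot(\gamma/2)\partial_\gamma+\tfrac34\partial_\alpha^2.
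\]
We add the walls $\gamma=0$ and $\gamma=2\pi$ to $\cW_1$, extend $U$ to them by Lemma \ref{lem:walls}, and let $\gamma$ reflect instantaneously there. Let $\Gamma(s)$ be the product, from left to right in order of time, of the maps of Lemma \ref{lem:walls}(a) met before time $s$. Once $\gamma$ has visited $0$, we multiply it on the right by $\Gamma_0$. Finally, let $g_0=\mathrm{id}$ and
\[
\partial_sg_s=\frac1{2r}\sum_i g_s\,\frac{e^{\mathrm i\theta_i(s)}+g_s}{e^{\mathrm i\theta_i(s)}-g_s},
\]
where $2r$ is the current number of points. Then $g_s(0)=0$, $g_s'(0)=e^s$, and $g_s$ maps $B_{e^{-s}/4}$ univalently into $\D$.

\begin{lemma}\label{lem:martingale}
If the base points of $\zeta$ lie in $B_{e^{-s}/8}$, then
\begin{equation}\label{eq:martingale}
U(\zeta;\theta)=\E_\theta\big[\Gamma(s)\,U(g_s\circ\zeta;\theta(s))\big].
\end{equation}
\end{lemma}

\begin{proof}
The process inside the expectation is bounded. It is continuous by Lemma \ref{lem:walls}, and it is a local martingale away from the walls by \eqref{eq:BPZ}. Only the reflections need attention.

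Consider the successive passages of $\gamma$ from $0$ to $\eps$. Since $U^0$ is smooth and does not depend on $\alpha$, Lemma \ref{lem:walls}(b) shows that $\Gamma_0U$ changes during a passage by at most $C\eps^{2/3}$ plus a constant times its duration. Near $0$ the scale function of $\gamma$ is comparable to $\gamma^{1/3}$, so the expected number of passages before time $s$ is $O(\eps^{-1/3})$. Their expected total duration tends to $0$. Their total contribution therefore vanishes as $\eps\to0$. The same argument applies at $\gamma=2\pi$.
\end{proof}

Fix $M\ge1$. Let $\cB_M$ be the Banach space of bounded Borel functions on $\cW_1\cup\dots\cup\cW_M$, with values in the corresponding spaces of vectors indexed by partitions. Our transfer operator is
\[
KF(\theta)=\E_\theta[\Gamma(1)F(\theta(1))].
\]
It is block triangular with respect to $r$. Let $K_r$ denote its diagonal blocks.

\begin{lemma}\label{lem:compact}
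Each $K_r$ is compact. Consequently $(1-zK)^{-1}$ is meromorphic on $\C$, and $\ker(1-zK)$ is finite dimensional for every $z$.
\end{lemma}

\begin{proof}
For $r\ge2$, $K_rF(\theta)=\E_\theta[F(\theta(1));\tau>1]$. By interior parabolic regularity, the image of the unit ball is equicontinuous on compact sets. By \eqref{eq:survival}, it is uniformly small near the walls. So $K_r$ is compact.

For $r=1$ we have $K_1=P^{\mathrm N}\Gamma_0+P^{\mathrm D}(1-\Gamma_0)$. Here $P^{\mathrm N}$ is the time-one operator of the reflected process, and $P^{\mathrm D}$ is that of the process killed at $\gamma=0$. With $x=\cos(\gamma/2)$,
\[
\cD=\tfrac34\big((1-x^2)\partial_x^2-\tfrac53x\partial_x+\partial_\alpha^2\big).
\]
Complete systems of eigenfunctions for the two boundary conditions are given by Jacobi polynomials:
\begin{equation}\label{eq:Jacobi}
e^{-\mathrm im\alpha}P_j^{(-1/6,-1/6)}(x),\qquad e^{-\mathrm im\alpha}(1-x)^{1/6}P_j^{(1/6,-1/6)}(x),
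\end{equation}
with $m\in\Z$ and $j\in\N$. The corresponding eigenvalues of $-\cD$ are
\begin{equation}\label{eq:low}
\begin{split}
\tfrac34j(j+\tfrac23)+\tfrac34m^2&=2\Delta_{1,j+1}+\tfrac34m^2,\\
\tfrac34(j+\tfrac16)(j+\tfrac56)+\tfrac34m^2&=2\Delta_{0,j+1/2}+\tfrac34m^2.
\end{split}
\end{equation}
The normalized eigenfunctions grow polynomially in the supremum norm. The eigenfunction expansions of $P^{\mathrm N}$ and $P^{\mathrm D}$ therefore converge in operator norm, and $K_1$ is compact.
\end{proof}

\subsection{The spectrum}

The operator $K$ has many eigenvalues that do not belong to the predicted spectrum. They are eliminated because the equations \eqref{eq:BPZ} hold separately for each marked point, and not only on average.

\begin{lemma}\label{lem:spectrum}
Let $\lambda\in\C$, $m\in\Z$ and $0\ne c\in\cB_M$. Suppose that $c=e^\lambda Kc$, that $\cD_ic=-\lambda c$ in each open chamber for all $i$, and that $c(\theta+\alpha)=e^{-\mathrm im\alpha}c(\theta)$. Then
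\[
\Big(\frac{\lambda+m}2,\frac{\lambda-m}2\Big)\in\cS.
\]
\end{lemma}

\begin{proof}
Let $r$ be the smallest index such that $c$ does not vanish on $\cW_r$. On that chamber $c=e^\lambda K_rc$.

Suppose that $r=1$. Some component of $\Gamma_0c$ or of $(1-\Gamma_0)c$ is then a nonzero multiple of one of the functions \eqref{eq:Jacobi}. It is annihilated by
\[
\cD_1-\cD_2=\partial_\alpha\big(\cot(\gamma/2)-6\partial_\gamma\big).
\]
If $m\ne0$, it is therefore proportional to $e^{-\mathrm im\alpha}(1-x^2)^{1/6}$, which is not of the form \eqref{eq:Jacobi}. Hence $m=0$, and \eqref{eq:low} gives the first two families in $\cS_0$.

Now let $n=2r\ge4$, and replace $c$ by a nonzero component. It is smooth in $\cW_r$ and tends to zero at the walls, by \eqref{eq:survival}. The cyclic shift $\theta\mapsto(\theta_2,\dots,\theta_n,\theta_1+2\pi)$ has order $n$ and permutes the $\cD_i$. We may thus assume that it multiplies $c$ by $e^{2\pi\mathrm i\nu_0}$, where $n\nu_0\in\Z$.

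Let $\psi=\prod_{i<j}\sin^{1/3}((\theta_j-\theta_i)/2)$ and $c_{ij}=\cot((\theta_i-\theta_j)/2)$. Then $n\cD=3\psi^{-2}\nabla\cdot\psi^2\nabla$. Using the identity $c_{ij}c_{il}+c_{ji}c_{jl}+c_{li}c_{lj}=-1$, one finds
\begin{equation}\label{eq:conjugate}
\psi^{-1}\cD_i\psi=3\partial_{\theta_i}^2+\sum_{j\ne i}c_{ij}(\partial_{\theta_i}-\partial_{\theta_j})-\frac{n^2-1}{12}.
\end{equation}
Let $\mathcal P$ be the space of symmetric finite linear combinations of the functions $e^{\mathrm i\nu\cdot\theta}$, with $\nu\in(\nu_0+\Z)^n$. Put $w_j=e^{\mathrm i\theta_j}$, and expand $c_{ij}=\mathrm i(w_i+w_j)/(w_i-w_j)$ in the region $|w_1|\gg\dots\gg|w_n|$. The operator \eqref{eq:conjugate} then sends $e^{\mathrm i\nu\cdot\theta}$, with $\nu_1\ge\dots\ge\nu_n$, to $-\lambda_i(\nu)e^{\mathrm i\nu\cdot\theta}$ plus lexicographically smaller terms, where
\[
\lambda_i(\nu)=\frac{n^2-1}{12}+3\nu_i^2+\sum_j|\nu_i-\nu_j|.
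\]

The average $\psi^{-1}\cD\psi$ is the Calogero--Sutherland operator. It preserves $\mathcal P$, is triangular for the dominance order, and is symmetric in $L^2(\psi^4d\theta)$. So $\mathcal P$ has an orthogonal basis of eigenfunctions, the Jack polynomials. The eigenvalues are $-n^{-1}\sum_i\lambda_i(\nu)$, and each has finite multiplicity. By the Stone--Weierstrass theorem, $\psi\mathcal P$ is dense in the subspace of $L^2(\psi^2d\theta)$ on which the cyclic shift acts by $e^{2\pi\mathrm i\nu_0}$.

To expand $c$ in this basis we must justify an integration by parts. Let $f$ be real and smooth in $\cW_r$, tending to zero at the walls, with $\cD f$ bounded. Then $f_\eps=\operatorname{sgn}(f)(|f|-\eps)_+$ has compact support, and
\[
\frac3n\int|\nabla f_\eps|^2\psi^2=-\int f_\eps\,(\cD f)\,\psi^2\le C.
\]
Hence $f_\eps\to f$ in the weighted Sobolev space $H^1$, and $\cD$ is symmetric on such functions. This applies to the real and imaginary parts of $c$ and of the elements of $\psi\mathcal P$. It follows that $c$ is orthogonal to all the eigenfunctions whose eigenvalue is not $-\lambda$. Thus $c=\psi P$ for some $P\in\mathcal P$.

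Let $\nu$ be the lexicographically largest exponent in $P$. The equation $\cD_1c=-\lambda c$ gives $\lambda=\lambda_1(\nu)$, and rotation covariance gives $m=-\sum_j\nu_j$. Put $s=2\nu_1\in\frac1r\Z$ and $N=\sum_j(\nu_1-\nu_j)\in\N$. Then
\[
\lambda=\frac{4r^2+9s^2-1}{12}+N,\qquad m=N-rs.
\]
This means that $(\lambda+m)/2=\Delta_{r,s}+N$ and $(\lambda-m)/2=\Delta_{r,-s}$.
\end{proof}

We can now expand $U$ as all the insertions approach the origin. Let $\cO\Subset\mathcal J$ be open and invariant under $\zeta\mapsto e^{\mathrm i\alpha}\zeta$. A function on $\cO$ has spin $m$ if this rotation multiplies it by $e^{\mathrm im\alpha}$. For large $t$, put $u_t(\zeta)=U(e^{-t}\zeta;\cdot)\in\cB_M$.

\begin{proposition}\label{prop:expansion}
Let $X>0$ not be the dimension of an element of $\cS$. There is an integer $J$, depending only on $X$, $M$ and the label set, such that
\begin{equation}\label{eq:expansion}
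u_t=\sum_{\substack{(h,\hb)\in\cS\\h+\hb<X}}\sum_{j=0}^Je^{-(h+\hb)t}\,t^j\,c_{h,\hb,j}+O(e^{-Xt})\qquad\text{in }C^\infty(\cO;\cB_M),
\end{equation}
where $c_{h,\hb,j}$ has spin $h-\hb$. If $e^{-\lambda t}t^jc$ is the leading term of the sum, then $c$ takes values in $\ker(1-e^\lambda K)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a recursion.} Fix a large $T$ and apply \eqref{eq:martingale} with $s=t-T$. The maps $z\mapsto g_s(e^{-t}z)$ are univalent on $B_{e^T/4}$, fix $0$ and have derivative $e^{-T}$ there, so they lie in a compact family. By Proposition \ref{prop:analytic}, all $\zeta$-derivatives of $u_t$ are bounded near $\overline\cO$, uniformly in $t\ge T$. So are all $t$-derivatives, since $\partial_tu_t=-(\ell_0+\bar\ell_0)u_t$.

Next apply \eqref{eq:martingale} with $s=1$. Writing $f_q(z)=g_1(qz)/(eq)$, we get
\[
u_t(\zeta)(\theta)=\E_\theta\big[\Gamma(1)\,u_{t-1}(f_q\circ\zeta)(\theta(1))\big]\quad\text{at }q=e^{-t}.
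\]
The map $f_q$ is holomorphic in $q$, with deterministic bounds, and $f_0=\mathrm{id}$. Taylor's formula in $q$ and $\bar q$ gives, for every $N$,
\begin{equation}\label{eq:recursion}
u_t=\sum_{n+n'<N}e^{-(n+n')t}K_{n,n'}u_{t-1}+O(e^{-Nt}).
\end{equation}
The error bound holds for all derivatives in $t$ and $\zeta$. Here $K_{0,0}=K$, and $K_{n,n'}$ is a differential operator in $\zeta$ whose coefficients are bounded operators on $\cB_M$. Since $f_{e^{\mathrm i\alpha}q}(z)=e^{-\mathrm i\alpha}f_q(e^{\mathrm i\alpha}z)$, the operator $K_{n,n'}$ raises the spin by $n-n'$.

\emph{Step 2: meromorphic continuation.} Let $\chi$ be smooth, equal to $0$ for $t\le T+1$ and to $1$ for $t\ge T+2$. Define
\[
w(\lambda)=\int\chi(t)e^{\lambda t}u_t\,dt,\qquad\Re\lambda<0.
\]
By \eqref{eq:recursion},
\begin{equation}\label{eq:Laplace}
(1-e^\lambda K)w(\lambda)=\sum_{0<n+n'<N}e^{\lambda-n-n'}K_{n,n'}w(\lambda-n-n')+R_N(\lambda).
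\end{equation}
The function $R_N$ is holomorphic for $\Re\lambda<N$ and decreases rapidly in closed vertical strips. By Lemma \ref{lem:compact}, this identity continues $w$ meromorphically to $\C$, one unit strip at a time. It also bounds the orders of the poles in $\Re\lambda<X$ in terms of $X$ and $K$ alone. At a leftmost pole $\lambda$, it shows that the leading Laurent coefficient is annihilated by $1-e^\lambda K$.

\emph{Step 3: location of the poles.} In terms of $u_t$, equation \eqref{eq:BPZ} reads
\[
\partial_tu_t=\cD_iu_t+2\sum_{n\ge1}e^{-nt}\big(e^{-\mathrm in\theta_i}\ell_n+e^{\mathrm in\theta_i}\bar\ell_n\big)u_t.
\]
Hence, as a distribution in each open chamber,
\begin{equation}\label{eq:LaplaceBPZ}
(\cD_i+\lambda)w(\lambda)+2\sum_{0<n<N}\big(e^{-\mathrm in\theta_i}\ell_n+e^{\mathrm in\theta_i}\bar\ell_n\big)w(\lambda-n)
\end{equation}
is holomorphic for $\Re\lambda<N$.

Let $w_m$ be the component of $w$ of spin $m$. Every pole of $w$ is a pole of some $w_m$. Let $\Sigma$ be the set of pairs $(\frac{\lambda+m}2,\frac{\lambda-m}2)$ such that $w_m$ has a pole at $\lambda$. Order $\Sigma$ by comparing pairs whose difference lies in $\N^2$. There are no poles with $\Re\lambda<0$, so every element lies above a minimal one.

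Take a minimal element, and let $c$ be the leading Laurent coefficient of $w_m$ at $\lambda$. Project \eqref{eq:Laplace} and \eqref{eq:LaplaceBPZ} onto spin $m$. The terms with shifted argument correspond to smaller pairs, so they are regular at $\lambda$. Therefore $c=e^\lambda Kc$ and $\cD_ic=-\lambda c$. The rotation invariance $U(e^{\mathrm i\alpha}\zeta;\theta+\alpha)=U(\zeta;\theta)$ gives $c(\zeta)(\theta+\alpha)=e^{-\mathrm im\alpha}c(\zeta)(\theta)$. Lemma \ref{lem:spectrum}, applied at a point $\zeta$ where $c(\zeta)\ne0$, shows that the minimal element belongs to $\cS$. Thus $\Sigma\subset\cS$. In particular all poles are real, and each involves finitely many spins.

\emph{Step 4: inversion.} The function $(1-e^\lambda K)^{-1}$ is periodic in $\Im\lambda$. In a vertical strip it is therefore bounded outside small disks around its poles. By Step 3, $w$ is holomorphic in those disks that are far from the real axis. Induction over strips, using \eqref{eq:Laplace} and the maximum principle, shows that $w$ decreases rapidly as $|\Im\lambda|\to\infty$. We may then move the contour in
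\[
\chi(t)u_t=\frac1{2\pi\mathrm i}\int_{\Re\lambda=-1}e^{-\lambda t}w(\lambda)\,d\lambda
\]
to the line $\Re\lambda=X$. The residues give \eqref{eq:expansion}, and the remaining claims follow from Step 2.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:expansion} and \ref{thm:main}(b), (c)}

It remains to remove the bound $M$ on the number of arcs, and to show that the coefficients are fields. Both steps rest on \eqref{eq:truncation}, which says that many interfaces rarely cross an annulus.

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
Let $\mathcal X_\rho$ be the closure, for $\|\cdot\|_\rho$, of the spin polynomials with label set $A$ and points in $B_\rho$. It is a Banach space of functions of the environment. Lemma \ref{lem:locality} extends to it by continuity. Define
\[
W_q(\phi,\theta)=U(\phi\circ q\zeta;\theta).
\]
By \eqref{eq:locality}, $W_q\in\mathcal X_\rho$ when $|q|$ is small enough. Fix $X>0$ that is not the dimension of an element of $\cS$.

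Let $\phi=bf$ be univalent from $B_\rho$ into $\D$, with $f(z)=z+b_2z^2+\cdots$. Then $|b|\le1/\rho$, the map $f$ lies in a compact family, and
\[
\phi\circ q\zeta=bq\,(f_q\circ\zeta),\qquad f_q(z)=z+b_2qz^2+b_3q^2z^3+\cdots.
\]
Apply Proposition \ref{prop:expansion} with $e^{-t}=|bq|$, and then expand each $c_{h,\hb,j}(f_q\circ\zeta)$ in $q$ and $\bar q$ by Taylor's formula. Since $u_t$ is bounded, there are no logarithms in dimension $0$, so all the factors involving $b$ are bounded. As $\cS+\N^2=\cS$, we obtain
\begin{equation}\label{eq:W}
W_q=\sum_{\substack{(h,\hb)\in\cS\\h+\hb<X}}\sum_jq^h\bar q^{\hb}(\log|q|)^j\,v_{h,\hb,j}+O(|q|^X)
\end{equation}
in each seminorm $\|\cdot\|_{\rho,M}$. By uniqueness of asymptotic expansions, the $v_{h,\hb,j}$ do not depend on $\rho$, $M$ or $X$. On boundary conditions with $r\le M$, they have the form (F1) and weight $(h,\hb)$.

Now choose $M$ so that $p_0^M<e^{-X}$, and let $J$ be the corresponding integer in Proposition \ref{prop:expansion}. Let $\mathsf S$ be the shift $W_q\mapsto W_{q/e}$, and set
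\[
W'_q=\prod_{\lambda}(\mathsf S-e^{-\lambda})^{J+1}\,W_q,
\]
where $\lambda$ runs over the dimensions smaller than $X$. This operation annihilates the sum in \eqref{eq:W} for $r\le M$, so $\|W'_q\|_{\rho,M}\le C|q|^X$. By scaling and \eqref{eq:truncation},
\[
\|W'_{q/e}\|_\rho=\|W'_q\|_{e\rho}\le C|q|^X+p_0^M\|W'_q\|_\rho.
\]
Iterating from an annulus $q_0/e\le|q|\le q_0$, we get $\|W'_q\|_\rho\le C|q|^X$.

For $\lambda<X$, the operator $\mathsf S-e^{-\lambda}$ is invertible on $\mathcal X_\rho$-valued sequences that are $O(e^{-Xn})$, with inverse $-\sum_{i\ge0}e^{(i+1)\lambda}\mathsf S^i$. Hence, uniformly for $q$ in the annulus,
\[
W_{qe^{-n}}=\sum_\lambda e^{-\lambda n}P_{\lambda,q}(n)+O(e^{-Xn})\qquad\text{in }\mathcal X_\rho,
\]
where the $P_{\lambda,q}$ are polynomials of degree at most $J$ with coefficients in $\mathcal X_\rho$.

Compare this with \eqref{eq:W} at each environment, and vary the argument of $q$ to separate the spins. We conclude that $v_{h,\hb,j}=0$ for $j>J$, that $v_{h,\hb,j}\in\mathcal X_\rho$, and that \eqref{eq:W} holds in the full norm $\|\cdot\|_\rho$. Logarithms enter only through $\log|bq|$, so the degree in $\log|b|$ is also at most $J$, and (F1) holds. Property (F2) follows by taking $\rho=1/n$. Thus $v_{h,\hb,j}\in\cV^A_{h,\hb}$.

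Finally, for small $\rho$, the map $u\mapsto\langle\omega_*u\;Y\rangle_\Omega$ extends to a bounded linear map on $\mathcal X_\rho$, by \eqref{eq:locality}. Applying it to \eqref{eq:W}, with $X$ slightly larger than the given order, proves \eqref{eq:OPE}. This also proves Theorem \ref{thm:expansion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Apply the preceding proof to a single field $v$, with $\zeta=\mathrm{id}$. Then $W_q(\phi,\theta)=v(\phi(q\,\cdot),\theta)$. By (F1), this is exactly a finite sum of terms proportional to $q^h\bar q^{\hb}(\log|q|)^j$. These must be the terms of \eqref{eq:W}. Setting $q=1$ writes $v$ as a finite sum of fields with weights in $\cS$. Fields of different weights are linearly independent, so the sum is direct.

Let $v\in\cV^A_{h,\hb}$. Take $X>h+\hb$ and $M$ as above. If $v$ vanishes for $r\le M$, then \eqref{eq:truncation} gives $\|v\|_{e^n\rho}=O(e^{-Xn})$. But $v(\phi(e^{-n}\cdot),\theta)$ is $e^{-(h+\hb)n}$ times a polynomial in $n$, so $v=0$. It is therefore enough to consider the restrictions of fields to $r\le M$.

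Write such a restriction as a sum of terms
\[
b^{h'}\bar b^{\hb'}(\log|b|)^j\,P_{h',\hb',j}(b_2,\bar b_2,\dots),
\]
where the $P_{h',\hb',j}$ are polynomials with coefficients in $\cB_M$. Give $b_n$ the degree $(n-1,0)$ and $\bar b_n$ the degree $(0,n-1)$. Then $P_{h',\hb',j}$ is homogeneous of degree $(h-h',\hb-\hb')$. Proposition \ref{prop:expansion}, applied to $v(e^{-t}\phi,\cdot)$, shows that $(h',\hb')\in\cS$ and $j\le J$. So only finitely many monomials can occur, and their list does not depend on $v$.

Filter $\cV^A_{h,\hb}$ by the leading order $|b|^\lambda(\log|b|)^j$ as $b\to0$. This filtration has finitely many steps. By the last claim of Proposition \ref{prop:expansion}, the coefficients at leading order lie in $\ker(1-e^\lambda K)$, which is finite dimensional by Lemma \ref{lem:compact}. Each quotient of the filtration is therefore finite dimensional, and so is $\cV^A_{h,\hb}$.
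\end{proof}

\end{document}
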